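\documentclass{amsart}
\usepackage{amssymb,latexsym}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\def\proof{\smallskip\noindent {\bf Proof: }}

\newcommand{\ww}{\mathbf{i}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[A multiplicative property of real elements]
{A multiplicative property of real dual canonical basis elements}
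\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $\B^*$ be the dual canonical basis attached to an arbitrary symmetrizable
Kac--Moody algebra, and let $b\in\B^*$ be real. We prove Leclerc's two
conjectures on the products $bb'$, $b'\in\B^*$. In particular, $bb'$ belongs to
$\B^*$ up to a power of $q$ exactly when $b$ and $b'$ $q$-commute.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\mathfrak{g}$ be a symmetrizable Kac--Moody algebra, and let $\B^*$ be the
dual canonical basis~\cite{kashiwara1},~\cite{lusztig} of one half of its
quantized enveloping algebra. One calls $b,b'\in\B^*$ multiplicative when
$bb'\in q^{\Z}\B^*$, and one says that they $q$-commute when
$b'b\in q^{\Z}bb'$. The first property implies the second~\cite{reineke}, and
Berenstein and Zelevinsky~\cite{bz} conjectured the converse.
Leclerc~\cite{leclerc} disproved this by finding elements $b$ with
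$b^2\notin q^{\Z}\B^*$. He called these imaginary, and the others real. What
remains of the conjecture is the following question, which Caldero and
Marsh~\cite{calderomarsh} studied for simple Lie algebras.

\begin{question}\label{question}
Suppose that $b\in\B^*$ is real and $q$-commutes with $b'\in\B^*$. Must $b$ and
$b'$ be multiplicative?
\end{question}

Leclerc~\cite[Conjectures 1 and 2]{leclerc} predicted more. If $b$ is real and
$bb'\notin q^{\Z}\B^*$, then the lowest and the highest power of $q$ in the
expansion of $bb'$ should each occur once, as the coefficients of two different
basis elements. Moreover, for fixed $b$, either of these two elements should
determine $b'$.

In type $A$, Question~\ref{question} was answered positively by
Caldero~\cite{caldero} when $b$ is a quantum flag minor, and by Caldero and
Marsh~\cite{calderomarsh} when $b$ is a $q$-commuting product of such minors.
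Kang, Kashiwara, Kim and Oh~\cite{kkko1},~\cite{kkko2} proved Leclerc's
conjectures for symmetric Cartan matrices, using $R$-matrices for quiver Hecke
algebras. For symmetrizable Cartan matrices, Qin~\cite{qin1} proved the first
conjecture when $b$ is a quantum cluster monomial of a quantum unipotent
subgroup containing $b'$. It is an open problem whether every real element of
such a subgroup is a cluster monomial; see~\cite{leepark}. As far as we know,
Question~\ref{question} has remained open for non-symmetric Cartan matrices,
including the series $B_n$ and $C_n$. Folding does not directly reduce it to the
symmetric case. The structure constants become traces, in which cancellation can
occur, so it is not clear that a real element unfolds to a real element.

We prove here both of Leclerc's conjectures for every real element and every
symmetrizable $\mathfrak{g}$ (Theorem~\ref{main}). Hence the answer to
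Question~\ref{question} is always yes (Corollary~\ref{answer}). The hypothesis
on $b$ cannot be weakened, as one sees by taking $b'=b$. We also characterize
the real elements of a quantum unipotent subgroup by their Newton polytopes, and
compute the two extreme powers of $q$ from these polytopes
(Theorem~\ref{criterion} and Corollary~\ref{exponents}).

The proof has three ingredients. In Section~3 we map $\B^*$ to a quantum torus
and show that, for \emph{every} monomial order, the nonzero images have distinct
leading exponents and leading coefficient $1$. For the lexicographic order this
is the string parametrization~\cite{bz}, and there are related results for the
orders attached to cluster seeds~\cite{qin2}. The analogue for theta functions
is the valuative independence of Cheung, Magee, Mandel and Muller~\cite{cmmm};
see also Fei's theorem on the vertices of $F$-polynomials~\cite{fei}.

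In Section~4 we study the twist $D$ of Kimura and Oya~\cite{kimuraoya}, and show
that left multiplication by $Dx$ is asymptotically adjoint to right
multiplication by $x$. This was suggested by the duality in localized categories
of modules over quiver Hecke algebras~\cite{kkop1} and by the bilinear form on
bosonic extensions~\cite{kkop2}. For real $b$ it gives $Db\cdot b\equiv 1$ at
$q=0$.

In Section~5 a lemma of convex geometry turns this congruence into the statement
that the origin is a vertex of the Newton polytope of $Db\cdot b$. The main
theorem follows in Section~6 by a descent argument.

We use neither $R$-matrices nor cluster algebras, so the proof is also new in
the symmetric case.

\section{Background and notation}
Let $\alpha_i$, $i\in I$, be the simple roots of $\mathfrak{g}$ and let $W$ be
its Weyl group. Let $\la\,,\,\ra$ be a $W$-invariant symmetric form on the weight
lattice with $\la\alpha_i,\alpha_i\ra\in 2\Z_{>0}$. Fix a weight $\rho$ with
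$2\la\rho,\alpha_i\ra=\la\alpha_i,\alpha_i\ra$ for all $i$, and put
$q_i=q^{\la\rho,\alpha_i\ra}$.

Let $U^+$ and $U^-$ be the two halves of the quantized enveloping algebra over
$\mathbb{Q}(q^{1/2})$, with generators $E_i$ and $F_i$. They are isomorphic, and
we work with $U^-$, graded by $|F_i|=\alpha_i$. Whenever we write $|x|$, the
element $x$ is homogeneous. The divided powers $E_i^{(a)}$, $F_i^{(a)}$ are zero
for $a<0$. Give $U^-\otimes U^-$ the product
$$(x\otimes y)(x'\otimes y')=q^{-\la |y|,|x'|\ra}xx'\otimes yy',$$
and let $r:U^-\to U^-\otimes U^-$ be the algebra homomorphism with
$r(F_i)=F_i\otimes 1+1\otimes F_i$. There is a nondegenerate symmetric form on
$U^-$ such that
$$(1,1)=1,\qquad (F_i,F_j)=\delta_{ij}(1-q_i^2)^{-1},\qquad
(xy,z)=(x\otimes y,r(z)).$$
These are the conventions of~\cite[1.2]{lusztig}, with $v=q^{-1}$.

Let $\B$ be the canonical basis and $\B^*\subset U^-$ its dual basis. For
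example, $F_i^*=(1-q_i^2)F_i$. Let $x\mapsto\overline{x}$ be the semilinear
involution of $U^-$ which fixes $\B^*$ pointwise and inverts $q^{1/2}$. Let
$\sigma$ be the linear antiautomorphism fixing the $F_i$, and let
$\delta_i^{(a)}$ be the adjoint of left multiplication by $F_i^{(a)}$.

\begin{proposition}\label{basic}
Let $b,b'\in\B^*$ and $x,y\in U^-$. \\
(i) We have $(b,b')\in\delta_{bb'}+q\Z[[q]]$, and $bb'$ is a
$\Z[q,q^{-1}]$-linear combination of elements of $\B^*$. \\
(ii) The map $\sigma$ permutes $\B^*$. \\
(iii) If $a$ is maximal such that $\delta_i^{(a)}b\neq0$, then
$\delta_i^{(a)}b\in\B^*$. \\
(iv) We have $\overline{xy}=q^{\la|x|,|y|\ra}\,\overline{y}\,\overline{x}$.
\end{proposition}
\proof For (i)--(iii), dualize~\cite[14.2--14.4]{lusztig}. For (iv),
see~\cite{reineke} and~\cite[Proposition 3.6]{kimura}.~$\Box$

\smallskip
Let $A$ be the space $U^-$ with the product
$$x\cdot y=q^{\la|x|,|y|\ra/2}xy.$$
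By (iv), the bar involution is an antiautomorphism of $A$. In particular,
$b\in\B^*$ is real if and only if $b\cdot b\in\B^*$.

Let $\ww=(i_1,\ldots,i_\ell)$ be a word in $I$, not necessarily reduced. Put
$F^{(\ba)}=F_{i_1}^{(a_1)}\cdots F_{i_\ell}^{(a_\ell)}$ for $\ba\in\Z^\ell$, and
define an alternating form on $\R^\ell$ by
$$\omega(\ba,\ba')=\frac12\sum_{k<l}\la\alpha_{i_k},\alpha_{i_l}\ra
(a_ka'_l-a_la'_k).$$
The quantum torus $\mathcal{T}$ has basis $X^{\ba}$, $\ba\in\Z^\ell$, product
$X^{\ba}\cdot X^{\ba'}=q^{\omega(\ba,\ba')}X^{\ba+\ba'}$, and grading
$|X^{\ba}|=\sum_ka_k\alpha_{i_k}$. The next map is Feigin's homomorphism;
see~\cite{berensteinrupel}.

\begin{lemma}\label{feigin}
The map $\Phi:A\to\mathcal{T}$, $\Phi(x)=\sum_{\ba}(x,F^{(\ba)})X^{\ba}$, is an
algebra homomorphism.
\end{lemma}
\proof
We have $r(F_i^{(c)})=\sum_{a+a'=c}q_i^{-aa'}F_i^{(a)}\otimes F_i^{(a')}$.
Multiplying these identities gives
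$$r(F^{(\bc)})=\sum_{\ba+\ba'=\bc}
q^{\omega(\ba,\ba')-\la|X^{\ba}|,|X^{\ba'}|\ra/2}F^{(\ba)}\otimes F^{(\ba')},$$
which is equivalent to the statement.~$\Box$

\smallskip
For a dominant weight $\lambda$, let $V(\lambda)$ be the simple module with
highest weight vector $u_\lambda$. Let $x\mapsto x^t$ be the anti-isomorphism
$U^-\to U^+$ taking $F_i$ to $E_i$. The module $V(\lambda)$ has a nondegenerate
symmetric form with $(u_\lambda,u_\lambda)=1$ and $(xu,u')=(u,x^tu')$.

Suppose that $\ww$ is a reduced decomposition of $w\in W$. Set
$u_{\ell+1}=u_\lambda$ and $u_k=F_{i_k}^{(c_k)}u_{k+1}$, where
$$c_k=2\la s_{i_{k+1}}\cdots s_{i_\ell}\lambda,\alpha_{i_k}\ra/
\la\alpha_{i_k},\alpha_{i_k}\ra.$$
Write $\bc(\lambda)=(c_1,\ldots,c_\ell)$, $u_{w\lambda}=u_1$ and
$V_w(\lambda)=U^+u_{w\lambda}$. Since $E_{i_k}u_{k+1}=0$, we have
\begin{equation}\label{sl2}
E_{i_k}^{(c_k-a)}u_k=F_{i_k}^{(a)}u_{k+1}\qquad\mbox{for all }a\in\Z.
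\end{equation}

\begin{theorem}\label{kashiwara} (Kashiwara) \\
(i) The nonzero vectors $Gu_\lambda$, $G\in\B$, are distinct and form a basis
$\B(\lambda)$ of $V(\lambda)$. \\
(ii) The space $V_w(\lambda)$ is spanned by the vectors $F^{(\ba)}u_\lambda$.
Each finite-dimensional subspace of $V(\lambda)$ lies in $V_w(\lambda)$ for some
$w$. \\
(iii) The nonzero vectors $G^tu_{w\lambda}$, $G\in\B$, are distinct elements of
$\B(\lambda)$.
\end{theorem}
\proof See~\cite{kashiwara1}, \cite[\S3.2]{kashiwara2}
and~\cite[\S8.2]{kashiwara3} respectively; see
also~\cite[\S3]{kimuraoya}.~$\Box$

\smallskip
We denote the basis dual to $\B(\lambda)$ by $\B^*(\lambda)$.

\section{Leading exponents}
In this section $\ww$ is an arbitrary word. We show that each monomial order on
$\mathcal{T}$ parametrizes the elements of $\B^*$ which are not killed by $\Phi$.

By an \emph{order} we mean a translation-invariant total order $\prec$ on
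$\Z^\ell$. It extends uniquely to $\mathbb{Q}^\ell$. The \emph{exponents} of a
nonzero element $x=\sum x_{\ba}X^{\ba}$ of $\mathcal{T}$ are the $\ba$ with
$x_{\ba}\ne0$. Their convex hull is the Newton polytope $P(x)$. The largest
exponent is written $\deg x$, and $x_{\deg x}$ is the leading coefficient. A
generic linear form on $\R^\ell$ defines an order, so each vertex of $P(x)$
equals $\deg x$ for some order. We have
$$\deg(x\cdot y)=\deg x+\deg y,\qquad P(x\cdot y)=P(x)+P(y).$$

\begin{definition}
A family $\mathcal{S}$ of nonzero elements of $\mathcal{T}$ is \emph{separated}
if, for every order, its members have distinct degrees and leading coefficient
$1$. Such a family is linearly independent. The members occurring in the
expansion of an element $x$ of its span are the \emph{constituents} of $x$.
\end{definition}

\begin{lemma}\label{constituents}
Let $\mathcal{S}$ be separated, let $x\neq0$ lie in its span, and fix an order.\\
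(i) Each constituent $z$ of $x$ satisfies $\deg z\preceq\deg x$ and
$P(z)\subset P(x)$. \\
(ii) Exactly one constituent, called the leading one, has degree $\deg x$. If
$x=y\cdot y'$ with $y,y'\in\mathcal{S}$, then its coefficient is
$q^{\omega(\deg y,\deg y')}$.
\end{lemma}
\proof The leading term of the constituent of largest degree cannot cancel. This
gives (ii) and the inequality in (i). Applying the inequality to the orders
defined by generic linear forms gives the inclusion.~$\Box$

\smallskip
We need quiver Hecke algebras, both for $\mathfrak{g}$ and for an unfolding of
$\mathfrak{g}$. To treat these together, let $\tilde I$ index the simple roots
$\tilde\alpha_j$ of a second symmetrizable Kac--Moody algebra. Let
$p:\tilde I\to I$ be a surjection such that distinct simple roots in the same
fibre are orthogonal.

Let $R=\bigoplus_\beta R(\beta)$ be a quiver Hecke algebra over $\mathbb{C}$ for
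$\tilde I$. If $\beta$ has height $N$, the graded algebra $R(\beta)$ is generated
by orthogonal idempotents $e(\nu)$, indexed by the words $\nu\in\tilde I^N$ of
weight $\beta$, and by elements $x_1,\ldots,x_N,\tau_1,\ldots,\tau_{N-1}$. A
choice of reduced decomposition of $s\in S_N$ defines an element $\tau_s$, with
$\tau_se(\nu)=e(s\nu)\tau_s$. We use the following facts. The first two are
in~\cite{kl1},~\cite{kl2}, and the third is in~\cite{rouquier},~\cite{vv}.
\begin{itemize}
\item[(R1)] The elements $\tau_sx_1^{n_1}\cdots x_N^{n_N}e(\nu)$ form a basis of
$R(\beta)$. Changing the reduced decomposition of $s$ changes such an element by
a linear combination of basis elements with shorter permutations.
\item[(R2)] Each simple graded module is finite-dimensional and has a unique
self-dual shift. The self-dual simple modules $L$ index a basis $\{[L]\}$ of
$\tilde U^-$ such that $([L],F_{\nu_1}\cdots F_{\nu_N})$ is the graded dimension
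of $e(\nu)L$. This is invariant under $q\mapsto q^{-1}$.
\item[(R3)] If the Cartan datum of $\tilde I$ is symmetric, then $R$ can be
chosen so that $\{[L]\}$ is the dual canonical basis $\tilde\B^*$.
\end{itemize}

A \emph{type} is a sequence $\gamma=(\gamma_1,\ldots,\gamma_\ell)$ with
$\gamma_k=\sum_{p(j)=i_k}\gamma_{kj}\tilde\alpha_j$, $\gamma_{kj}\in\Z_{\ge0}$.
Define $[\gamma]\in\mathbb{Q}^\ell$ and $F^{(\gamma)}\in\tilde U^-$ by
$$[\gamma]_k=\frac{1}{\#p^{-1}(i_k)}\sum_{p(j)=i_k}\gamma_{kj},\qquad
F^{(\gamma)}=\prod_{k=1}^{\ell}\ \prod_{p(j)=i_k}F_j^{(\gamma_{kj})}.$$
Let $e_\gamma$ be the sum of the $e(\nu)$ over the words $\nu$ made of consecutive
blocks of weights $\gamma_1,\ldots,\gamma_\ell$. Put
$R_\gamma=R(\gamma_1)\otimes\cdots\otimes R(\gamma_\ell)\subset
e_\gamma Re_\gamma$. The component of $\tilde U^-$ of weight $\gamma_k$ has
dimension one. So by (R2), $R_\gamma$ has only one simple graded module up to
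shift, and $([L],F^{(\gamma)})$ is its graded multiplicity in $e_\gamma L$.

\begin{lemma}\label{klr}
Fix an order, and let $L$ be a self-dual simple module with $e_\gamma L\neq0$ for
some type $\gamma$. Among these types there is exactly one for which $[\gamma]$
is maximal. It satisfies $([L],F^{(\gamma)})=1$, and it determines $L$.
\end{lemma}
\proof
Let $\gamma,\gamma'$ be types with $[\gamma]=[\gamma']=\ba$, and let $J$ be the
two-sided ideal of $R$ generated by the $e_\eta$ with $[\eta]\succ\ba$. We claim
that
\begin{equation}\label{corner}
e_{\gamma'}Re_\gamma\subset J\ \mbox{ if }\gamma'\ne\gamma,\qquad
e_\gamma Re_\gamma\subset R_\gamma+J.
\end{equation}
Take a basis element $\xi=\tau_sx_1^{n_1}\cdots x_N^{n_N}e(\nu)$ of
$e_{\gamma'}Re_\gamma$, and argue by induction on the length of $s$. For
$1\le t\le N$, let $k(t)$ be the number of the block of $\gamma$ containing
position $t$, and $k'(t)$ the number of the block of $\gamma'$ containing
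position $s(t)$. Then $i_{k(t)}=p(\nu_t)=i_{k'(t)}$. If $k=k'$, then
$\gamma=\gamma'$ and $\xi\in R_\gamma$.

Suppose that $k\ne k'$. Put $k^-=\min(k,k')$ and $k^+=\max(k,k')$, and define two
types by $\gamma^\pm_l=\sum_{k^\pm(t)=l}\tilde\alpha_{\nu_t}$. Then
$[\gamma^-]+[\gamma^+]=2\ba$. Also $[\gamma^-]\neq[\gamma^+]$, because
$\sum_tk^-(t)<\sum_tk^+(t)$. Hence $[\gamma^\epsilon]\succ\ba$ for one of the two
signs $\epsilon$.

Let $s'$ be the permutation which sorts the positions by increasing value of
$k^\epsilon$, keeping tied positions in their original order. If $t<t'$ and
$s(t)<s(t')$, then $k(t)\le k(t')$ and $k'(t)\le k'(t')$, so $s'(t)<s'(t')$. Thus
every inversion of $s'$ is an inversion of $s$, and $s=s''s'$ with lengths
adding. Now
$$\tau_{s'}e(\nu)=e_{\gamma^\epsilon}\tau_{s'}e(\nu)\in J.$$
By (R1), $\xi$ is congruent modulo $J$ to a combination of basis elements of
$e_{\gamma'}Re_\gamma$ with shorter permutations. This proves~(\ref{corner}).

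Now choose $\gamma$ with $e_\gamma L\ne0$ and $\ba=[\gamma]$ maximal, so that
$JL=0$. As $L=Re_\gamma L$, the first inclusion in~(\ref{corner}) shows that
$\gamma$ is unique. By the second, $e_\gamma(R/J)e_\gamma$ is a quotient of
$R_\gamma$. Its simple module $e_\gamma L$ is therefore simple over $R_\gamma$. So
$([L],F^{(\gamma)})$ is a power of $q$, and it equals $1$ by self-duality.
Finally, the simple $R/J$-modules not killed by $e_\gamma$ correspond bijectively
to the simple $e_\gamma(R/J)e_\gamma$-modules, and up to shift there is only one
of these.~$\Box$

\smallskip
We use folding in the following form.

\begin{theorem}\label{folding} (Lusztig)
One can choose $\tilde I$ with a symmetric Cartan datum, a diagram automorphism
$\phi$ of $\tilde I$ whose orbits are the fibres of $p$, and an injection
$b\mapsto\tilde b$ from $\B^*$ to the $\phi$-fixed elements of $\tilde\B^*$, with
the following property. For each $\phi$-fixed type $\gamma$ there is a graded
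vector space of graded dimension $(\tilde b,F^{(\gamma)})$, with an automorphism
of graded trace $(b,F^{([\gamma])})$.
\end{theorem}
\proof This is the construction of $\B$ in~\cite[Chapters 12--14]{lusztig}; see
also~\cite{mcnamara}. The vector space is the multiplicity space of the simple
perverse sheaf attached to $\tilde b$ in the complex attached to
$F^{(\gamma)}$.~$\Box$

\begin{theorem}\label{separated}
For every word $\ww$, the nonzero elements $\Phi(b)$, $b\in\B^*$, form a separated
family.
\end{theorem}
\proof
Fix an order $\prec$, and let $\Phi(b)\neq0$. Take $\tilde I$ as in
Theorem~\ref{folding}, and write $\tilde b=[L]$ by (R3). The set of types with
$e_\gamma L\ne0$ is nonempty and $\phi$-stable, and $[\phi\gamma]=[\gamma]$. So the
type $\gamma$ given by Lemma~\ref{klr} is $\phi$-fixed. An automorphism of a
one-dimensional space has nonzero trace, so Theorem~\ref{folding} gives
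$\deg\Phi(b)=[\gamma]$. This vector determines the $\phi$-fixed type $\gamma$,
hence $L$, hence $b$. The degrees are therefore distinct.

It remains to find the leading coefficient. We may append letters to $\ww$.
Indeed, order the longer exponents first by minus the sum of the new coordinates,
then by $\prec$ on the old ones, and then lexicographically. The leading term of
$\Phi(b)$ is then unchanged. We append sufficiently many copies of a list of $I$.
By Proposition~\ref{basic}(iii), applying the maximal nonzero
$\delta_{i_k}^{(a)}$ for $k=1,2,\ldots$ now takes each element of $\B^*$ of weight
$|b|$ to $1$. So the images under $\Phi$ of these elements are nonzero, and have
leading coefficient $1$ for the lexicographic order. In particular $\Phi$ is
injective in this weight.

Now apply Lemma~\ref{klr} with $\tilde I=I$. It shows that the basis $\{[L]\}$ of
this weight space has separated image under $\Phi$. Compare the two bases using
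the lexicographic order. There is an $L$ such that $\Phi([L])$ and $\Phi(b)$ have
the same lexicographic leading term. Then $[L]$ occurs in $b$, and $b$ occurs in
$[L]$, both with coefficient $1$. In each basis the degrees for $\prec$ are
distinct, so
$$\deg\Phi([L])\preceq\deg\Phi(b)\preceq\deg\Phi([L]).$$
Thus $\Phi([L])$ is the leading constituent of $\Phi(b)$ for $\prec$ as well, and
the leading coefficient of $\Phi(b)$ is $1$.~$\Box$

\section{Properties of the twist}
In this section $\ww$ is a reduced decomposition of $w\in W$. We first recall the
twist of Kimura and Oya~\cite[Theorem 6.1]{kimuraoya}. We include its
construction, since the exact powers of $q$ matter. We then prove an adjunction
formula.

Let $\lambda=n\rho$ with $n\ge1$. For $u\in V(\lambda)$, define
$u^\flat,u^\sharp\in A$ by
$$(u^\flat,x)=(u,xu_\lambda),\qquad (u^\sharp,x)=(u_{w\lambda},xu),
\qquad x\in U^-.$$
If $u$ has weight $\lambda-\beta$, then $|u^\flat|=\beta$ and
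$|u^\sharp|=\lambda-w\lambda-\beta$. The map $\flat$ is injective and takes
$\B^*(\lambda)$ into $\B^*$. Its image contains any given element of $A$ when $n$
is large. By Theorem~\ref{kashiwara}(iii), the nonzero $u^\sharp$ with
$u\in\B^*(\lambda)$ are distinct elements of $\B^*$. Put
$$C=u_\rho^\sharp,\qquad \bc=\bc(\rho),\qquad \kappa=\rho+w\rho.$$
Then $|C|=\rho-w\rho$ is orthogonal to $\kappa$.

\begin{lemma}\label{product}
Let $\lambda,\lambda'\in\Z_{>0}\rho$. There is a bilinear map $*$ from
$V(\lambda)\times V(\lambda')$ to $V(\lambda+\lambda')$ such that, for $u,u'$ of
weights $\lambda-\beta$, $\lambda'-\beta'$,
\begin{align*}
(u*u')^\flat&=q^{\la\beta,\beta'\ra/2-\la\beta,\lambda'\ra}\,
u^\flat\cdot u'^\flat,\\
(u*u')^\sharp&=q^{\la\lambda+w\lambda-\beta,\,\lambda'-w\lambda'-\beta'\ra/2}\,
u^\sharp\cdot u'^\sharp.
\end{align*}
\end{lemma}
\proof
Write $\xi,\xi'$ for the weights of $u,u'$. The tensor product
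$V(\lambda)\otimes V(\lambda')$ is a module under
\begin{align*}
F_i(u\otimes u')&=F_iu\otimes u'+q^{\la\alpha_i,\xi\ra}u\otimes F_iu',\\
E_i(u\otimes u')&=q^{-\la\alpha_i,\xi'\ra}E_iu\otimes u'+u\otimes E_iu'.
\end{align*}
If $r(x)=\sum x_1\otimes x_2$, it follows that
\begin{equation}\label{tensor}
x(u\otimes u')=\sum q^{\la|x_2|,\xi\ra}x_1u\otimes x_2u'.
\end{equation}
The operators $E_i$ and $F_i$ are adjoint for the form
$$(u\otimes u',v\otimes v')=q^{\la\xi,\xi'\ra-\la\lambda,\lambda'\ra}(u,v)(u',v').$$
Embed $V(\lambda+\lambda')$ in the tensor product by
$u_{\lambda+\lambda'}\mapsto u_\lambda\otimes u_{\lambda'}$.
Applying~(\ref{tensor}) to one divided power at a time shows that
$u_{w(\lambda+\lambda')}\mapsto u_{w\lambda}\otimes u_{w\lambda'}$. The adjoint
$\pi$ of this embedding is a module map. Put $u*u'=\pi(u\otimes u')$.
By~(\ref{tensor}),
\begin{align*}
((u*u')^\flat,x)&=(u\otimes u',x(u_\lambda\otimes u_{\lambda'}))
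=q^{\la\xi,\xi'\ra-\la\lambda,\lambda'\ra+\la\beta',\lambda\ra}
(u^\flat u'^\flat,x),\\
((u*u')^\sharp,x)&=(u_{w\lambda}\otimes u_{w\lambda'},x(u\otimes u'))
=q^{\la\xi'-w\lambda',\xi\ra}(u^\sharp u'^\sharp,x).
\end{align*}
Passing to the product of $A$ gives the result.~$\Box$

\begin{lemma}\label{opposite}
(i) We have $\Phi(C)=X^{\bc}$. \\
(ii) Let $u\in V(n\rho)$ be a weight vector. If $\Phi(u^\flat)=0$, then
$u^\sharp=0$. Otherwise, let $\ba$ be the lexicographically smallest exponent of
$\Phi(u^\flat)$. Then $n\bc-\ba$ is an exponent of $\Phi(u^\sharp)$.
\end{lemma}
\proof
(i) By Theorem~\ref{kashiwara}(ii), we have
$(u_1,F^{(\ba)}u_\rho)=(E_{i_1}^{(a_1)}u_1,u')$ with
$u'=F_{i_2}^{(a_2)}\cdots F_{i_\ell}^{(a_\ell)}u_\rho\in U^+u_2$. This vanishes for
$a_1>c_1$ by~(\ref{sl2}), and for $a_1<c_1$ by comparing weights. For $a_1=c_1$ it
equals $(u_2,u')$, and we conclude by induction on $\ell$.

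(ii) If $\Phi(u^\flat)=0$, then $u$ is orthogonal to $V_w(n\rho)$, so $u^\sharp=0$.
For the second assertion, take $c_k$ and $u_k$ with respect to $\lambda=n\rho$. We
claim that, for $\ba\in\Z_{\ge0}^\ell$ and $0\le k\le\ell$, the difference
$$E_{i_k}^{(c_k-a_k)}\cdots E_{i_1}^{(c_1-a_1)}u_1-
F_{i_1}^{(a_1)}\cdots F_{i_k}^{(a_k)}u_{k+1}$$
is a combination of vectors $F_{i_1}^{(a'_1)}\cdots F_{i_k}^{(a'_k)}u_{k+1}$ with
$(a'_1,\ldots,a'_k)$ lexicographically smaller than $(a_1,\ldots,a_k)$. Indeed, on
a weight space $E_i^{(m)}F_j^{(a)}$ equals $F_j^{(a)}E_i^{(m)}$ plus a combination
of the $F_j^{(a-t)}E_i^{(m-t)}$ with $t>0$. To pass from $k-1$ to $k$, apply
$E_{i_k}^{(c_k-a_k)}$, move it to the right, and use~(\ref{sl2}).

Take $k=\ell$ and $\ba$ as in the statement, and pair with $u$. We obtain
$(u^\sharp,F^{(n\bc-\ba)})=(u^\flat,F^{(\ba)})\ne0$.~$\Box$

\smallskip
Let $A_w=\sum_nV(n\rho)^\sharp$. By Lemma~\ref{product} this is a subalgebra of
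$A$. It has the basis $\B^*\cap A_w$, which consists of the nonzero $u^\sharp$ with
$u\in\bigcup_n\B^*(n\rho)$. It is the quantum unipotent subgroup attached to
$w$~\cite{kimura},~\cite{kimuraoya}, and it equals $A$ if $W$ is finite and $w$ is
its longest element.

By Lemma~\ref{opposite}(ii), $\Phi$ kills no element of $\B^*\cap A_w$. So $\Phi$ is
injective on $A_w$ by Theorem~\ref{separated}. We identify $A_w$ with its image,
and let $\A$ be the subalgebra of $\mathcal{T}$ generated by $A_w$ and
$C^{-1}=X^{-\bc}$. Define a linear bijection $T$ of $\A$ by
$$Ty=q^{\la\kappa,|y|\ra/2}\,C\cdot y.$$
Lemma~\ref{product} gives
\begin{equation}\label{shift}
(u_\rho*u)^\flat=u^\flat,\qquad (u_\rho*u)^\sharp=T(u^\sharp).
\end{equation}
By the first identity, $u\mapsto u_\rho*u$ maps $\B^*(n\rho)$ into
$\B^*((n+1)\rho)$. By the second, $T$ maps $\B^*\cap A_w$ into itself. So for $y$
in this set, $y$, $C$ and $Ty$ are all bar-invariant, and hence
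\begin{equation}\label{central}
C\cdot y=q^{-\la\kappa,|y|\ra}\,y\cdot C.
\end{equation}
This relation extends to all homogeneous $y\in\A$. It says that
$2\omega(\bc,\ba)=-\la\kappa,|y|\ra$ for each exponent $\ba$ of $y$. Thus $T$
translates exponents by $\bc$ without changing coefficients, and
\begin{equation}\label{translate}
T^ny\cdot T^{n'}y'=q^{\la\kappa,\,n'|y|-n|y'|\ra/2}\,T^{n+n'}(y\cdot y').
\end{equation}
It follows that
$$\B_w=\bigcup_{n\ge0}T^{-n}(\B^*\cap A_w)$$
is a separated basis of $\A$. From now on, constituents in $\A$ are taken with
respect to $\B_w$.

\begin{definition}
For $x\in A$, choose $n$ and $u\in V(n\rho)$ with $x=u^\flat$. The \emph{twist} of
$x$ is $Dx=T^{-n}(u^\sharp)\in\A$. By~(\ref{shift}), it does not depend on $n$.
\end{definition}

\begin{proposition}\label{twist}
(i) The map $D:A\to\A$ is an algebra homomorphism with the same kernel as $\Phi$,
and $|Dx|=-|x|$. \\
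(ii) It maps $\{b\in\B^*:\Phi(b)\neq0\}$ injectively into $\B_w$. \\
(iii) Let $x\in A_w$ be nonzero and homogeneous, and let $\ba$ be its
lexicographically smallest exponent. Then $-\ba$ is an exponent of $Dx$.
\end{proposition}
\proof
Everything except multiplicativity follows from Lemma~\ref{opposite}(ii) and the
properties of $\flat$ and $\sharp$. Let $x=u^\flat$ and $x'=u'^\flat$ be as in
Lemma~\ref{product}, with $\lambda=n\rho$ and $\lambda'=n'\rho$.
By~(\ref{translate}),
$$u^\sharp\cdot u'^\sharp=q^{\la\kappa,\,n\beta'-n'\beta\ra/2}\,
T^{n+n'}(Dx\cdot Dx').$$
So $D(x\cdot x')=Dx\cdot Dx'$ follows from Lemma~\ref{product} and the identity
$$\la n\kappa-\beta,\lambda'-w\lambda'-\beta'\ra+\la\kappa,n\beta'-n'\beta\ra
=\la\beta,\beta'\ra-2\la\beta,\lambda'\ra.\quad\Box$$

Let $\partial_i$ be the operator on $A$ adjoint to $y\mapsto y\cdot F_i^*$, and put
$d_i=DF_i^*$.

\begin{lemma}\label{inner}
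The algebra $A_w$ is stable under $\partial_i$, and for $z\in A_w$ we have
$$\partial_iz=d_i\cdot z-q^{\la|z|,\alpha_i\ra}\,z\cdot d_i.$$
\end{lemma}
\proof
From $r(xF_i)=r(x)r(F_i)$ we obtain the Leibniz rule
$$\partial_i(y\cdot z)=\partial_iy\cdot z+q^{\la|y|,\alpha_i\ra}\,y\cdot\partial_iz.$$
The definitions give
$\partial_i(u^\sharp)=(1-q_i^2)q^{\la|u^\sharp|-\alpha_i,\alpha_i\ra/2}
(F_iu)^\sharp$, so $A_w$ is stable. We have $(F_iu_\rho)^\flat=F_i^*$, so that
$(F_iu_\rho)^\sharp=Td_i$. As $\la|C|-\alpha_i,\alpha_i\ra=-\la\kappa,\alpha_i\ra$,
this gives
$$\partial_iC=(1-q_i^2)q^{-\la\kappa,\alpha_i\ra}\,C\cdot d_i.$$
Apply $\partial_i$ to~(\ref{central}) with $y=z$, move $C$ to the left, and cancel
$q^{-\la\kappa,\alpha_i\ra}C$. The result is
$$(1-q_i^2)\,d_i\cdot z+q_i^2\,\partial_iz=
\partial_iz+(1-q_i^2)q^{\la|z|,\alpha_i\ra}\,z\cdot d_i,$$
which is the required formula.~$\Box$

\smallskip
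Let $\ord f\in\frac12\Z\cup\{\infty\}$ be the order of
$f\in\mathbb{Q}(q^{1/2})$ at $q=0$. For $y=\sum_{c\in\B_w}y_cc$, put
$o(y)=\min_c\ord y_c$. Given $y,z\in\A$, we have $T^ny,T^nz\in A_w$ for large $n$,
and we set
$$(y,z)_n=(T^ny,T^nz).$$
By Proposition~\ref{basic}(i), $(c,c')_n\in\delta_{cc'}+q\Z[[q]]$ for
$c,c'\in\B_w$. Hence $\ord(y,z)_n\ge o(y)+o(z)$, and for $y\neq0$ and $c\in\B_w$,
\begin{equation}\label{estimates}
\ord\big((y,c)_n-y_c\big)>o(y),\qquad
\ord\Big((y,y)_n-\sum_{c'}y_{c'}^2\Big)>2o(y).
\end{equation}
Note that $\sum y_{c'}^2$ has order exactly $2o(y)$, since squares of rational
numbers cannot cancel. We write $f_n\sim g_n$ if $\ord(f_n-g_n)\to\infty$ as
$n\to\infty$.

\begin{proposition}\label{adjoint}
Let $x\in A_w$ and $y,z\in\A$. Then: \\
(i) $(y\cdot x,z)_n\sim(y,Dx\cdot z)_n$; \\
(ii) $(y\cdot x,y\cdot x)_n\sim(Dx\cdot y,Dx\cdot y)_n$, and so
$o(y\cdot x)=o(Dx\cdot y)$.
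\end{proposition}
\proof
(i) We may assume that $x,y,z$ are homogeneous. Extend $\partial_i$ from $A_w$ to
$\A$ by the formula of Lemma~\ref{inner}. By~(\ref{translate}),
\begin{equation}\label{limit}
\partial_i(T^nz)=q^{-n\la\kappa,\alpha_i\ra/2}\,
T^n\big(d_i\cdot z-q_i^{2n}q^{\la|z|,\alpha_i\ra}\,z\cdot d_i\big).
\end{equation}
Also by~(\ref{translate}), $(y\cdot x,z)_n$ equals
\begin{equation}\label{expression}
q^{n\la\kappa,|x|\ra/2}\,(T^ny\cdot x,T^nz).
\end{equation}
With the product taken in $A$, this expression makes sense for every homogeneous
$x\in A$, and it is linear in $x$. So it is enough to compare it with
$(y,Dx\cdot z)_n$ when $x=F_{j_1}^*\cdot\ldots\cdot F_{j_m}^*$. In that case
$(T^ny\cdot x,T^nz)=(T^ny,\partial_{j_1}\cdots\partial_{j_m}T^nz)$.
By~(\ref{limit}), the expression~(\ref{expression}) is then
$(y,Dx\cdot z+z_n)_n$, where $z_n$ is a finite sum of terms $q^{kn}z'$, with $k>0$
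and $z'\in\A$ independent of $n$. Since $o(z_n)\to\infty$, this proves (i).

(ii) By (i) and the symmetry of the forms,
$$(y\cdot x,y\cdot x)_n\sim(y,Dx\cdot y\cdot x)_n=((Dx\cdot y)\cdot x,y)_n
\sim(Dx\cdot y,Dx\cdot y)_n.$$
The last assertion follows from~(\ref{estimates}).~$\Box$

\section{Newton polytopes of real elements}
We keep the notation of Section~4, and characterize the real elements of
$\B^*\cap A_w$. We begin with a lemma which holds for any alternating form
$\omega$ on $\R^\ell$.

\begin{lemma}\label{convex}
Let $P,P'\subset\R^\ell$ be convex polytopes with $0\in P+P'$. Suppose that
$\omega(\ba',\ba)>0$ whenever $\ba\in P$, $\ba'\in P'$ and $\ba+\ba'$ is a nonzero
vertex of $P+P'$. Then: \\
(i) the origin is a vertex of $P+P'$; \\
(ii) if $\bg$ is the vertex of $P$ with $-\bg\in P'$, then $\omega(\bp,\bg)>0$ for
every nonzero $\bp\in P+P'$.
\end{lemma}
\proof
Recall that a vertex of $P+P'$ is the sum of a point of $P$ and a point of $P'$ in
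only one way, and that both points are vertices.

(i) Let $h$ and $H$ be the support functions of $P$ and $P+P'$. Thus, for a linear
form $\theta$ on $\R^\ell$, $h(\theta)=\max_P\theta$ and
$H(\theta)=\max_{P+P'}\theta\ge0$. Both functions are Lipschitz. For almost every
$\theta$, the second maximum is attained at a single vertex $\ba+\ba'$, and then
$\nabla h(\theta)=\ba$ and $\nabla H(\theta)=\ba+\ba'$.

Suppose that the origin is not a vertex. Then there is $\delta>0$ with
$\omega(\nabla H,\nabla h)\ge\delta$ almost everywhere. If $f$ is smooth with
compact support, integration by parts and the skew-symmetry of $\omega$ give
$$\int\omega(\nabla f,\nabla h)\,d\theta=0.$$
As $\nabla h$ is bounded, this extends by density to all Lipschitz $f$ such that
$f$ and $\nabla f$ are integrable. Since $H\ge0$, we may take
$f(\theta)=\exp(-H(\theta)-\varepsilon\|\theta\|)$, where $\varepsilon>0$ and
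$\|\ \|$ is a Euclidean norm. We obtain
$$\delta\int f\le\int f\,\omega(\nabla H,\nabla h)
=-\varepsilon\int f\,\omega(\nabla\|\theta\|,\nabla h)\le\varepsilon M\int f,$$
where $M$ does not depend on $\varepsilon$. This is false for small $\varepsilon$.

(ii) Let $\bp$ be a vertex of $P+P'$ adjacent to the origin. The edge $[0,\bp]$ is
the sum of a face $[\bg,\bg+t\bp]$ of $P$ and a face $[-\bg,-\bg+(1-t)\bp]$ of
$P'$, for some $t\in[0,1]$. By hypothesis,
$$0<\omega(-\bg+(1-t)\bp,\ \bg+t\bp)=\omega(\bp,\bg).$$
The polytope $P+P'$ lies in the cone generated by these vertices $\bp$, so (ii)
follows.~$\Box$

\begin{theorem}\label{criterion}
An element $b\in\B^*\cap A_w$ is real if and only if the origin is a vertex of
$P(b)+P(Db)$. In that case, let $\bg$ be the lexicographically smallest exponent
of $b$. Then $\omega(\ba,\bg)>0$ for all $\ba\in P(b)\setminus\{\bg\}$ and all
$\ba\in P(Db)\setminus\{-\bg\}$.
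\end{theorem}
\proof
Suppose that $b$ is real, so that $b\cdot b\in\B_w$. Apply
Proposition~\ref{adjoint}(ii) with $x=y=b$. By~(\ref{estimates}), we find that
$o(Db\cdot b)=0$, and that the values $m_c\in\mathbb{Q}$ at $q=0$ of the
coefficients of $Db\cdot b$ satisfy $\sum_cm_c^2=1$. By
Proposition~\ref{adjoint}(i), $(1,Db\cdot b)_n\sim(b,b)_n$, so $m_1=1$. Hence
every constituent of $Db\cdot b$ other than $1$ has a coefficient of positive
order.

Let $\ba+\ba'$ be a nonzero vertex of $P(b)+P(Db)$, with $\ba\in P(b)$ and
$\ba'\in P(Db)$. Choose an order for which $\deg b=\ba$ and $\deg Db=\ba'$. By
Lemma~\ref{constituents}(ii), the leading constituent of $Db\cdot b$ is not $1$,
and its coefficient is $q^{\omega(\ba',\ba)}$. Therefore $\omega(\ba',\ba)>0$.

By Proposition~\ref{twist}(iii) we have $-\bg\in P(Db)$, so Lemma~\ref{convex}
applies. The origin is thus a vertex. The inequalities follow, because
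$P(b)-\bg$ and $P(Db)+\bg$ are contained in $P(b)+P(Db)$.

Conversely, suppose that the origin is a vertex, and choose an order with
$\deg b+\deg Db=0$. Let $z$ be a constituent of $b\cdot b$. By
Proposition~\ref{twist}, $Dz$ is a constituent of $Db\cdot Db$, and
$\deg z+\deg Dz\succeq0$. Since $\deg z\preceq2\deg b$ and
$\deg Dz\preceq-2\deg b$, we must have $\deg z=2\deg b$. So the leading
constituent of $b\cdot b$ is the only one, and its coefficient is $1$.~$\Box$

\begin{remark}\rm
The following example illustrates the conventions. In type $A_2$, take
$\ww=(1,2,1)$ and $b=F_1^*=X^{(1,0,0)}+X^{(0,0,1)}$. Then $\bg=(0,0,1)$,
$Db=X^{(0,0,-1)}$, and $Db\cdot b=1+qX^{(1,0,-1)}$.
\end{remark}

\section{Products with a real element}
We say that an element $x$ of $A$, or of $\A$, \emph{begins with} a basis element
$c$ if the coefficient of $c$ in $x$ is a power $q^m$, and all the other
coefficients have order greater than $m$.

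First let $b\in\B^*\cap A_w$ be real, and let $\bg$ be as in
Theorem~\ref{criterion}. Fix an order such that $\ba\prec\ba'$ whenever
$\omega(\ba,\bg)>\omega(\ba',\bg)$; for instance, break ties lexicographically. By
Theorem~\ref{criterion},
\begin{equation}\label{degrees}
\deg b=\bg,\qquad\deg Db=-\bg.
\end{equation}
For nonzero $x\in\A$, put
$$\mu(x)=\min_{\ba\in P(x)}\omega(\ba,\bg)=\omega(\deg x,\bg).$$
Then $\mu$ is additive on products, $\mu(b)=\mu(Db)=0$, and $\mu(z)\ge\mu(x)$ for
each constituent $z$ of $x$. By Proposition~\ref{twist}(iii),
\begin{equation}\label{bound}
\mu(z)+\mu(Dz)\le0\qquad\mbox{for }z\in\B^*\cap A_w.
\end{equation}

\begin{proposition}\label{descent}
For every $y\in\B^*\cap A_w$, the product $y\cdot b$ begins with its leading
constituent. This constituent has degree $\deg y+\bg$ and coefficient
$q^{\mu(y)}$.
\end{proposition}
\proof
The second sentence is Lemma~\ref{constituents}(ii). In particular,
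$o(y\cdot b)\le\mu(y)$. Call $y$ \emph{bad} if some constituent $z$ of $y\cdot b$,
other than the leading one, has a coefficient of order $o(y\cdot b)$. We must show
that there are no bad elements.

Let $y$ and $z$ be such a pair. We first show that $z$ is bad too.
By~(\ref{degrees}),
$$\deg(Db\cdot z)=\deg z-\bg\prec\deg y,$$
so $y$ is not a constituent of $Db\cdot z$. For large $n$,
Proposition~\ref{adjoint} and~(\ref{estimates}) now give
$$o(y\cdot b)=\ord(y\cdot b,z)_n=\ord(y,Db\cdot z)_n>o(Db\cdot z)=o(z\cdot b).$$
Hence $o(z\cdot b)<\mu(y)\le\mu(z)$. The leading constituent of $z\cdot b$ has
coefficient $q^{\mu(z)}$, so $z$ is bad.

A bad element $z_0$ would therefore give an infinite sequence $z_0,z_1,\ldots$ in
$\B^*\cap A_w$, in which $z_{k+1}$ is a constituent of $z_k\cdot b$ other than the
leading one. The lattice points $\bp_k=\deg z_k-k\bg$ decrease strictly for
$\prec$, so they are distinct. By Lemma~\ref{constituents}(i), we have
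$P(z_k)\subset P(z_0)+kP(b)$, and so
$$\bp_k\in P(z_0)+K,\qquad\mbox{where }K=\R_{\ge0}(P(b)-\bg).$$
By Proposition~\ref{twist}, $Dz_{k+1}$ is a constituent of $Dz_k\cdot Db$. So
$\mu(Dz_k)\ge\mu(Dz_0)$, and~(\ref{bound}) gives
$$\omega(\bp_k,\bg)=\mu(z_k)\le-\mu(Dz_0).$$
By Theorem~\ref{criterion}, the linear form $\omega(\,\cdot\,,\bg)$ is strictly
positive on the polyhedral cone $K$ away from the origin. The points $\bp_k$ thus
lie in a bounded set, which is a contradiction.~$\Box$

\begin{corollary}\label{exponents}
Let $b,y\in\B^*\cap A_w$, with $b$ real. The lowest and highest powers of $q$ in
the expansion of $y\cdot b$ are $q^{\mu(y)}$ and $q^{-\mu(Dy)}$.
\end{corollary}
\proof
The lowest power is given by Proposition~\ref{descent}. By~(\ref{translate}), that
proposition holds for all elements of $\B_w$, and in particular for $Dy$. So
$o(b\cdot y)=o(Dy\cdot b)=\mu(Dy)$, by Proposition~\ref{adjoint}(ii). Now apply the
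bar involution.~$\Box$

\smallskip
We now return to the whole basis $\B^*$ and to the usual product of $U^-$, and prove
Leclerc's conjectures.

\begin{theorem}\label{main}
Let $\mathfrak{g}$ be a symmetrizable Kac--Moody algebra, and let $b\in\B^*$ be
real. For each $b'\in\B^*$ there are elements $b\diamond b'$ and $b'\diamond b$ of
$\B^*$ such that one of the following holds. \\
(i) The two elements are equal, and $bb'\in q^{\Z}(b\diamond b')$. \\
(ii) The two elements are distinct, and there are integers $m<s$ such that
$$bb'=q^m(b\diamond b')+q^s(b'\diamond b)+\sum_cf_c\,c,\qquad
f_c\in q^{m+1}\Z[q]\cap q^{s-1}\Z[q^{-1}],$$
where $c$ runs over the other elements of $\B^*$.

Moreover, the maps $b'\mapsto b\diamond b'$ and $b'\mapsto b'\diamond b$ are
injective.
\end{theorem}
\proof
Fix the weight $\beta'$ of $b'$. Choose $n$ such that $V(n\rho)^\flat$ contains the
components of $A$ of weights $|b|$, $\beta'$, $2|b|$ and $|b|+\beta'$. By
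Theorem~\ref{kashiwara}(ii), we can then choose $w$ so that $\Phi$ is injective on
these four components. By Proposition~\ref{twist}, $D$ maps the elements of $\B^*$
of these weights injectively into $\B_w$.

The elements $b_1=T^nDb$ and $y=T^nDb'$ lie in $\B^*\cap A_w$.
By~(\ref{translate}), we have $b_1\cdot b_1=T^{2n}D(b\cdot b)$, so $b_1$ is real.
Similarly, $y\cdot b_1$ equals $T^{2n}D(b'\cdot b)$ up to a power of $q^{1/2}$.
Proposition~\ref{descent}, applied to $b_1$, now shows that $b'b$ begins with an
element of $\B^*$. We call it $b'\diamond b$. It satisfies
$$\deg T^{2n}D(b'\diamond b)=\deg T^nDb'+\deg b_1.$$
As $\B_w$ is separated, $b'\diamond b$ determines $b'$.

The element $\sigma(b)$ is also real. Applying the above to
$\sigma(b')\sigma(b)$, we see that $bb'$ begins with an element $b\diamond b'$ of
$\B^*$, which again determines $b'$. Let $q^m$ be its coefficient.

By Proposition~\ref{basic}(iv), $bb'$ equals $\overline{b'b}$ up to a power of $q$.
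So the coefficient of $b'\diamond b$ in $bb'$ is a power $q^s$, and all the other
coefficients lie in $q^{s-1}\Z[q^{-1}]$. If $b\diamond b'\neq b'\diamond b$, this
gives (ii). Otherwise $m=s$, and the remaining coefficients lie in
$q^{m+1}\Z[q]\cap q^{m-1}\Z[q^{-1}]=0$. This gives (i).~$\Box$

\smallskip
This settles Question~\ref{question}.

\begin{corollary}\label{answer}
Let $b,b'\in\B^*$, and suppose that one of them is real. Then $bb'\in q^{\Z}\B^*$
if and only if $b'b\in q^{\Z}bb'$.
\end{corollary}
\proof
By Proposition~\ref{basic}(iv), both conditions are symmetric in $b$ and $b'$, and
the first implies the second. So let $b$ be real and $b'b\in q^{\Z}bb'$. Then
$bb'$ and $b'b$ begin with the same element. Thus $b\diamond b'=b'\diamond b$, and
we are in case (i) of Theorem~\ref{main}.~$\Box$

\smallskip
Induction on the number of factors gives our last statement.

\begin{corollary}
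Let $b_1,\ldots,b_k\in\B^*$ $q$-commute in pairs, and suppose that at most one of
the $k$ factors is imaginary. Then $b_1\cdots b_k\in q^{\Z}\B^*$. In particular,
every power of a real element lies in $q^{\Z}\B^*$.
\end{corollary}

\begin{thebibliography}{99}
\bibitem{berensteinrupel} A. Berenstein and D. Rupel, \emph{Quantum cluster
characters of Hall algebras}, Selecta Math. 21 (2015), 1121--1176.

\bibitem{bz} A. Berenstein and A. Zelevinsky, \emph{String bases for quantum
groups of type $A_r$}, Adv. Soviet Math. 16 (1993), 51--89.

\bibitem{caldero} P. Caldero, \emph{A multiplicative property of quantum flag
minors}, Represent. Theory 7 (2003), 164--176.

\bibitem{calderomarsh} P. Caldero and R. Marsh, \emph{A multiplicative property of
quantum flag minors II}, J. London Math. Soc. 69 (2004), 608--622.

\bibitem{cmmm} M.-W. Cheung, T. Magee, T. Mandel and G. Muller, \emph{Valuative
independence and cluster theta reciprocity}, arXiv:2505.09585.

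\bibitem{fei} J. Fei, \emph{Combinatorics of $F$-polynomials}, Int. Math. Res.
Not. (2023).

\bibitem{kkko1} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Simplicity of
heads and socles of tensor products}, Compos. Math. 151 (2015), 377--396.

\bibitem{kkko2} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Monoidal
categorification of cluster algebras}, J. Amer. Math. Soc. 31 (2018), 349--426.

\bibitem{kashiwara1} M. Kashiwara, \emph{On crystal bases of the $q$-analogue of
universal enveloping algebras}, Duke Math. J. 63 (1991), 465--516.

\bibitem{kashiwara2} M. Kashiwara, \emph{The crystal base and Littelmann's refined
Demazure character formula}, Duke Math. J. 71 (1993), 839--858.

\bibitem{kashiwara3} M. Kashiwara, \emph{Crystal bases of modified quantized
enveloping algebra}, Duke Math. J. 73 (1994), 383--413.

\bibitem{kkop1} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Localizations for
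quiver Hecke algebras}, Pure Appl. Math. Q. 17 (2021), 1465--1548.

\bibitem{kkop2} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Global bases for
bosonic extensions of quantum unipotent coordinate rings}, Proc. London Math. Soc.
(2025).

\bibitem{kl1} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to
categorification of quantum groups I}, Represent. Theory 13 (2009), 309--347.

\bibitem{kl2} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to
categorification of quantum groups II}, Trans. Amer. Math. Soc. 363 (2011),
2685--2700.

\bibitem{kimura} Y. Kimura, \emph{Quantum unipotent subgroup and dual canonical
basis}, Kyoto J. Math. 52 (2012), 277--331.

\bibitem{kimuraoya} Y. Kimura and H. Oya, \emph{Twist automorphisms on quantum
unipotent cells and dual canonical bases}, Int. Math. Res. Not. (2021);
arXiv:1701.02268.

\bibitem{leclerc} B. Leclerc, \emph{Imaginary vectors in the dual canonical basis
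of $U_q(\mathfrak{n})$}, Transform. Groups 8 (2003), 95--104.

\bibitem{leepark} K.-H. Lee and E. Park, \emph{Imaginary elements and crystals for
quantum groups}, arXiv:2610.32040.

\bibitem{lusztig} G. Lusztig, \emph{Introduction to quantum groups},
Birkh\"auser, 1993.

\bibitem{mcnamara} P. J. McNamara, \emph{Folding KLR algebras}, arXiv:1603.05768.

\bibitem{qin1} F. Qin, \emph{An analog of Leclerc's conjecture for bases of quantum
cluster algebras}, SIGMA 16 (2020), 122.

\bibitem{qin2} F. Qin, \emph{Dual canonical bases and quantum cluster algebras},
arXiv:2003.13674.

\bibitem{reineke} M. Reineke, \emph{Multiplicative properties of dual canonical
bases of quantum groups}, J. Algebra 211 (1999), 134--149.

\bibitem{rouquier} R. Rouquier, \emph{Quiver Hecke algebras and 2-Lie algebras},
Algebra Colloq. 19 (2012), 359--410.

\bibitem{vv} M. Varagnolo and E. Vasserot, \emph{Canonical bases and
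KLR-algebras}, J. Reine Angew. Math. 659 (2011), 67--100.
\end{thebibliography}
\end{document}
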